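\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand\Pr{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\RR{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\diam{\operatorname{diam}}
\newcommand\area{\operatorname{area}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}
\title{The critical probability for Voronoi percolation in the plane is $1/2$
without independence or symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Colour the Voronoi cells of a set $Z\subset\RR^2$ black independently with
probability $p$. Bollob\'as and Riordan proved that the critical probability is
$1/2$ when $Z$ is a Poisson process. We prove the same for every stationary point
process of finite intensity, in general position, whose typical cell has finite
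mean square diameter. No mixing, positive association or rotational symmetry is
assumed. We also show that the critical probability is $1/2$, with exponential
decay below it, for every individual Delone set in general position.

The main step is a Russo--Seymour--Welsh inequality for arbitrary tilings with
three tiles at each vertex, which bounds a crossing probability in terms of an
effective conductance. We deduce it from an orthogonality relation found in the
recent proof of Cardy's formula for the Poisson model. The inequality also proves
a conjecture of Benjamini, and answers his question about its converse: a plane
triangulation of bounded degree percolates at $1/2$ if and only if it is transient.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}\label{sec_intro}

Site percolation on a triangulation of the plane is self-dual at $p=1/2$: a
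quadrilateral is crossed either by a black path in one direction or by a white
path in the other, and the two colours play the same role. It is natural to expect
that the critical probability is then $1/2$ for any reasonably homogeneous
triangulation. However, the proofs that begin with the work of Harris~\cite{Harris}
and Kesten~\cite{Kesten} use much more than duality. They need the model to be
periodic, or to be built from independent random variables in a symmetric way.
Our aim is to remove these requirements for Voronoi percolation.

We first fix notation. For a locally finite set $Z\subset\RR^2$ and $z\in Z$, the
\emph{cell} $V(z)$ with \emph{centre} $z$ consists of the points of the plane that
are at least as close to $z$ as to any other point of $Z$. We call $Z$
\emph{non-degenerate} if it is non-empty, every cell is bounded, and no point lies
in more than three cells. The cells are then convex polygons, and two cells that
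meet share an edge. In this case we write $z\sim z'$ for their centres; this
defines the Delaunay triangulation of $Z$.

Each cell is coloured black with probability $p$ and white otherwise,
independently of the others. Throughout, $\Pr_p$ and $\E_p$ refer to the colouring
alone, with $Z$ held fixed. Let $C_0$ be the component of the origin in the union
of the black cells, with $C_0=\emptyset$ if the origin lies in no black cell. Let
$\theta_Z(p)$ be the probability that $C_0$ is unbounded, and $\chi_Z(p)$ the
expected number of cells in $C_0$. The two critical probabilities are
\[
 p_H(Z)=\inf\{p:\theta_Z(p)>0\}\quad\hbox{and}\quad
 p_T(Z)=\inf\{p:\chi_Z(p)=\infty\}.
\]
We write $f_p(\rho,s)$ for the probability that $[0,\rho s]\times[0,s]$ contains a
black path joining its left and right sides.

For a Poisson process $Z$, Zvavitch~\cite{Zv} showed that there is no percolation
at $1/2$, and Bollob\'as and Riordan~\cite{BR} proved that the critical probability
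is $1/2$, with exponential decay below it. A great deal more is now known about
this model. Tassion~\cite{Tassion} proved box-crossing estimates, and Ahlberg,
Griffiths, Morris and Tassion~\cite{AGMT} obtained quenched versions of them.
Duminil-Copin, Raoufi and Tassion~\cite{DRT} proved that the transition is sharp in
every dimension. Two recent preprints of OpenAI establish Cardy's
formula~\cite{OA} and near-critical universality~\cite{OA2}. The value $1/2$ has
also been obtained for other tessellations built from Poisson processes; see, for
example,~\cite{BR2}.

Much less is known for other sets $Z$. If $Z$ is periodic, then $p_H=1/2$ follows
from Sheffield's non-coexistence theorem~\cite{Sheffield} and the sharpness of the
phase transition~\cite{AB}. Glazman, Harel and Zelesko~\cite{GHZ} proved that there
is no percolation at $1/2$ on unimodular, invariantly amenable planar graphs. This
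gives $p_H\ge1/2$ for stationary point processes of finite intensity. As far as we
know, the opposite inequality was open even for the Ginibre process. We prove it
under a single moment condition.

\begin{theorem}\label{th_stat}
Let $Z$ be a stationary point process in $\RR^2$ of finite intensity that is almost
surely non-degenerate, and suppose that
\begin{equation}\label{moment}
 \E\sum_{z\in Z\cap[0,1)^2}\ \sum_{z'\sim z}|z-z'|^2<\infty .
\end{equation}
Then $p_T(Z)=p_H(Z)=1/2$ almost surely. More precisely, almost every $Z$ has the
following properties.
\begin{enumerate}
\item[\rm(i)] If $p>1/2$, then with $\Pr_p$-probability $1$ there is an unbounded
black component.
\item[\rm(ii)] If $p<1/2$, then $\Pr_p(\diam C_0\ge n)=O(n^{-K})$ for every $K$.
\item[\rm(iii)] $\theta_Z(1/2)=0$, and for every $\rho>0$,
\[
 0<\liminf_{s\to\infty}f_{1/2}(\rho,s)\le\limsup_{s\to\infty}f_{1/2}(\rho,s)<1 .
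\]
\end{enumerate}
\end{theorem}

Condition \eqref{moment} holds whenever the typical cell has finite mean square
diameter; see the appendix. It is satisfied by the Poisson process, the Ginibre
process, the zeros of the planar Gaussian analytic function, and stationary
hard-disc Gibbs processes at any activity. A condition of the same type appears in
the work of Gwynne, Miller and Sheffield~\cite{GMS} on random walks.

The set $Z$ need not be random at all. It is a \emph{Delone set} with parameters
$a,b>0$ if its points are at mutual distance at least $a$ and every disc of radius
$b$ contains one of them. Below, $|C_0|$ may denote the area of $C_0$, its
diameter, or the number of its cells.

\begin{theorem}\label{th_delone}
Every non-degenerate Delone set $Z$ has $p_T(Z)=p_H(Z)=1/2$, and satisfies
{\rm(i)} and {\rm(iii)} above. For each $p<1/2$ there is a $c>0$, depending only on
$p$ and the parameters of $Z$, such that $\Pr_p(|C_0|\ge n)\le e^{-cn}$ for all
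$n\ge1$.
\end{theorem}

Both results come from Theorem~\ref{th_RSW} below, which applies to any tiling of a
quadrilateral with three tiles at each vertex. It says that, at $p=1/2$,
\begin{equation}\label{informal}
 \Pr(\hbox{there is a black left--right crossing})\ge e^{-7-15\,\mathcal C},
\end{equation}
where $\mathcal C$ is the effective conductance between the top and the bottom in
the adjacency graph of the tiles. Benjamini~\cite{Benjamini} predicted that
crossing probabilities are governed by coarse conformal structure in this way. He
conjectured that transient plane triangulations of bounded degree percolate at
$1/2$, and asked whether recurrent ones do not. Peled~\cite{Peled} proved both
statements with $1/2$ replaced by absolute constants close to $1$ and to $0$
respectively. From \eqref{informal} we obtain them as they were posed. Here a
\emph{plane triangulation} is an infinite, locally finite, one-ended, simple
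triangulation.

\begin{theorem}\label{th_benj}
Let $G$ be a plane triangulation of bounded degree. Site percolation on $G$ with
$p=1/2$ almost surely has an infinite cluster if $G$ is transient, and almost
surely has none if $G$ is recurrent.
\end{theorem}

The paper is arranged as follows. Section~\ref{sec_ingred} lists the results that
we quote, and Section~\ref{sec_prelim} contains definitions. We prove
\eqref{informal} in Section~\ref{sec_RSW}. Section~\ref{sec_scales} shows that a
stationary process looks irregular at only a few scales, and
Section~\ref{sec_above} gives a sharp-threshold estimate at the remaining scales.
The main theorems are deduced in Section~\ref{sec_proofs}.

Two ideas in Section~\ref{sec_RSW} are borrowed. The first is the orthogonality
relation of Lemma~\ref{l_orth}, which is taken, with its proof,
from~\cite[Section~2.1]{OA}; it is a relative of the identity of Khristoforov and
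Smirnov~\cite{KS}. In~\cite{OA} it is used to control sums along interfaces, while
box-crossing estimates for the Poisson model are imported from earlier work. Our
observation is that the relation itself bounds the expected number of crossing
clusters by a conductance (Lemma~\ref{l_count}), and so yields box-crossing
estimates for general tilings. The second borrowed idea is the division of a
boundary arc into pieces that each send out paths of both colours, which is due to
Glazman, Harel and Zelesko~\cite{GHZ}. No result of~\cite{OA} or~\cite{GHZ} is used
without proof.

We should also say what is not proved. In the generality of Theorem~\ref{th_stat}
the decay we obtain is only superpolynomial, and we do not know whether
\eqref{moment} can be omitted. We say nothing about scaling limits. Benjamini's
further conjecture about arbitrary square tilings is not settled here, since a tile
with many neighbours can make $\mathcal C$ large.

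\section{External ingredients}\label{sec_ingred}

We shall use Harris' Lemma~\cite{Harris}: under a product measure, two increasing
events are positively correlated, as are two decreasing events. Our sharp-threshold
tool is the inequality of O'Donnell, Saks, Schramm and Servedio~\cite{OSSS}.
Combined with Russo's formula~\cite{Russo}, it takes the following form.

\begin{lemma}\label{l_OSSS}
Let $A$ be a monotone event depending on finitely many independent bits, each equal
to $1$ with probability $p$. Suppose that a randomized algorithm decides whether
$A$ holds by reading bits one at a time, and that each bit is read with probability
at most $\delta$. Then
\[
 \Big|\frac{d}{dp}\Pr_p(A)\Big|\ge\frac1\delta\,\Pr_p(A)\big(1-\Pr_p(A)\big).
\]
\end{lemma}

The next lemma is a standard counting estimate; a proof may be found
in~\cite[Section~2]{BR}.

\begin{lemma}\label{l_kdep}
For every $k$ there are $p_1,c>0$ with the following property. Suppose that each
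site of $\Z^2$ is open with probability at most $p_1$, and that the states of any
two sets of sites at graph distance at least $k$ are independent. Then for all
$n\ge1$ the open cluster of the origin has at least $n$ sites with probability at
most $e^{-cn}$.
\end{lemma}

Write $Q(x,s)=x+[-s,s]^2$ and $Q(s)=Q(0,s)$. We need the ergodic theorem for random
measures~\cite[Section~12.2]{DV}: if $\mu$ is a stationary random measure on $\RR^2$
of finite intensity, then $\mu(Q(s))/s^2$ converges almost surely to a finite limit
as $s\to\infty$.

Finally, Theorem~\ref{th_benj} uses two facts about circle packings. By the theorem
of He and Schramm~\cite{HS}, a plane triangulation of bounded degree is the
tangency graph of a circle packing whose carrier is the plane in the recurrent
case, and the open unit disc in the transient case. Here the carrier is the union
of the triangles formed by the centres of the circles at each face, and the packing
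is locally finite in its carrier. By the ring lemma of Rodin and
Sullivan~\cite{RS}, the ratio of the radii of two tangent circles is bounded in
terms of the maximum degree.

\section{Basic preliminaries}\label{sec_prelim}

\subsection{Tiled quadrilaterals}

Let $D$ be a closed Jordan domain with four marked boundary points, its
\emph{corners}. These divide $\partial D$ into four closed arcs, called in
anticlockwise order the \emph{top}, \emph{left side}, \emph{bottom} and \emph{right
side}. A \emph{tiling} of $D$ is a finite connected plane graph $\Gamma$ with
$\partial D\subset\Gamma\subset D$, in which every vertex has degree $3$, no corner
is a vertex, and every bounded face is bounded by a cycle. Multiple edges are
allowed. The closures of the bounded faces are the \emph{tiles}, and an edge is
\emph{inner} if it does not lie in $\partial D$. The vertices of $\Gamma$ cut the
top and the bottom into \emph{segments}, and each segment $\sigma$ belongs to a
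single tile $V_\sigma$.

Colour the tiles black and white. A \emph{cluster} is a component of the union of
the tiles of one colour. Let $H(D)$ be the event that some black cluster meets both
the left and the right side. Since all vertices have degree $3$, black and white
paths cannot cross, and $H(D)$ fails exactly when some white cluster meets both the
top and the bottom.

The \emph{energy} of a real function $g$ on the tiles is
\[
 \cE(g)=\sum_{e}\big(g(V_e)-g(V'_e)\big)^2
 +\sum_{\sigma\subset\mathrm{top}}\big(1-g(V_\sigma)\big)^2
 +\sum_{\sigma\subset\mathrm{bottom}}g(V_\sigma)^2,
\]
where the first sum is over inner edges, and $V_e,V'_e$ are the tiles on the two
sides of $e$. The conductance $\mathcal C$ in \eqref{informal} is $\min_g\cE(g)$.

Suppose that convex polygons tile a neighbourhood of a compact convex set $D$,
three meeting at each vertex. Their intersections with $D$ are convex, and form a
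tiling of $D$ provided that $\partial D$ is in general position. Distinct tiles
come from distinct polygons, so their colours are independent. General position can
be achieved by an arbitrarily small change in $D$. Our estimates leave room for
such changes, and we make them silently. If $D$ lies within one polygon, then
$H(D)$ has probability $1/2$ at $p=1/2$, and the lower bounds below hold trivially.

\subsection{Regular sets}

Given a non-degenerate set $Z$, define a measure $\mu$ on $\RR^2$ by
\[
 \mu(S)=\sum_{z\in Z\cap S}\ \sum_{z'\sim z}|z-z'|^2 .
\]
Let $\Lambda\ge1$. A square $S$ of side $r$ is \emph{good} if $Z\cap S\ne\emptyset$
and $\mu(S)\le\Lambda r^2$, and \emph{bad} otherwise. We say that $Z$ is
\emph{$(\Lambda,r)$-regular on} a set $U$ if all the squares $x+[-r/2,r/2)^2$,
$x\in r\Z^2$, that meet $U$ are good. In this case
\begin{equation}\label{near}
 y\in U\cap V(z)\quad\hbox{implies}\quad|y-z|\le\sqrt2\,r<2r .
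\end{equation}

\section{Crossing a rectangle at $p=1/2$}\label{sec_RSW}

In this section $p=1/2$. The following result takes the place of the
Russo--Seymour--Welsh Theorem.

\begin{theorem}\label{th_RSW}
For every tiled quadrilateral $D$ and every real function $g$ on its tiles,
\[
 \Pr_{1/2}\big(H(D)\big)\ge\exp\big(-7-15\,\cE(g)\big).
\]
\end{theorem}

The proof occupies the next three subsections, in which $D$ and $\Gamma$ are fixed.

\subsection{An orthogonality relation}

Regard the outside of $D$ as black, and let $\eta$ be the set of edges of $\Gamma$
that have black on one side and white on the other. Then $\eta$ is a union of
vertex-disjoint cycles. Every such union arises from exactly one colouring, so
$\eta$ is uniformly distributed on these unions.

Consider triples $(\eta,L,C)$, where $L$ is a cycle of $\eta$ and $C$ is a component
of the topological space $\Gamma\setminus L$. The vertices of $L$ are removed as
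well as its edges, so $C$ may be a single open edge. For complex functions $F,G$ of
such triples, set
\[
 \langle F,G\rangle=\E_{1/2}\sum_{L,C}F(\eta,L,C)\,\overline{G(\eta,L,C)} .
\]
For an edge $e$, let $X_e(\eta,L,C)$ be $1$ if the interior of $e$ lies in $C$, and
$0$ otherwise. For a vertex $t$, let $e_0(t),e_1(t),e_2(t)$ be the edges at $t$ in
anticlockwise order. With $\omega=e^{2\pi i/3}$, put
\[
 Y_t=\sum_{j=0}^2\omega^jX_{e_j(t)} .
\]

\begin{lemma}[\cite{OA}]\label{l_orth}
We have $\|Y_t\|^2=3/4$ for every vertex $t$, and $\langle Y_t,Y_u\rangle=0$
whenever $t\ne u$.
\end{lemma}

\begin{proof}
If $L$ avoids $t$, then the three edges at $t$ lie in one component of
$\Gamma\setminus L$, so $Y_t(\eta,L,C)=0$ for every $C$. If $L$ passes through $t$,
then only one edge at $t$ is not in $L$, so $|Y_t|$ is $1$ for one component and $0$
for the others. Thus $\|Y_t\|^2$ is the probability that the three faces at $t$ do
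not all have the same colour, namely $3/4$.

Now let $t\ne u$. Subdivide $e_j(t)$ at a point $t_j$ close to $t$, and $e_k(u)$ at
a point $u_k$ close to $u$, for $j,k\in\{0,1,2\}$. For a set $B$ of vertices of the
subdivided graph with $|B|$ even, let $\cG(B)$ be the family of edge sets whose
vertices of odd degree are exactly those in $B$. Taking the symmetric difference
with suitable paths shows that all these families have the same size. A member of
$\cG(\{t_j,u_k\})$ consists of a path from $t_j$ to $u_k$ together with some
cycles, all vertex-disjoint.

Fix a cycle $L$. If $t_j$ and $u_k$ do not lie in a common component of
$\Gamma\setminus L$, then no member of $\cG(\{t_j,u_k\})$ contains $L$. If they do,
then the symmetric difference with a path joining them in that component is a
bijection between the members of $\cG(\emptyset)$ containing $L$ and the members of
$\cG(\{t_j,u_k\})$ containing $L$. Summing over $L$, we see that
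$\langle X_{e_j(t)},X_{e_k(u)}\rangle$ is the mean number of cycles in a member of
$\cG(\{t_j,u_k\})$.

For $\xi\in\cG(\{t,u\})$, let $n_{jk}(\xi)$ be the number of cycles in the symmetric
difference of $\xi$ with the two short edges $tt_j$ and $uu_k$. This operation is a
bijection from $\cG(\{t,u\})$ to $\cG(\{t_j,u_k\})$. Hence it is enough to show
that, for each $\xi$,
\begin{equation}\label{cancel}
 \sum_{j,k}\omega^{j-k}\,n_{jk}(\xi)=0 .
\end{equation}
Note that a term depending on only one of $j$ and $k$ contributes nothing to this
sum.

If $t$ has degree $1$ in $\xi$, then changing $j$ merely moves one end of the path,
so $n_{jk}$ does not depend on $j$. The same applies to $u$. Suppose then that both
have degree $3$. Apart from the six short edges and some cycles, $\xi$ consists of
three disjoint paths pairing up the points $t_j$ and $u_k$. After the operation,
the two points $t_i$ with $i\ne j$ are joined through $t$, and the two points $u_i$
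with $i\ne k$ are joined through $u$. There are two cases.

In the first, exactly one of the three paths runs from some $t_a$ to some $u_b$,
and the other two return to the vertex near which they started. Then $n_{jk}$ is a
constant plus $1_{\{j=a\}}+1_{\{k=b\}}$, and \eqref{cancel} holds.

In the second, each $t_j$ is joined to some $u_{\pi(j)}$, and $n_{jk}$ is a constant
plus $1_{\{k=\pi(j)\}}$. Three disjoint paths from $t$ to $u$ in the plane have
opposite cyclic orders at their two ends, so $\pi(j)\equiv\ell-j\pmod3$ for some
$\ell$. The sum in \eqref{cancel} is therefore
$\omega^{-\ell}\sum_j\omega^{2j}=0$.
\end{proof}

\subsection{Counting crossing clusters}

Let $N$ be the number of white clusters that meet both the top and the bottom, but
meet neither the left nor the right side.

\begin{lemma}\label{l_count}
For every real function $g$ on the tiles, $\E_{1/2}N\le\cE(g)$.
\end{lemma}

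\begin{proof}
If the top or the bottom contains no vertex, then it lies in a single tile, which
meets both sides, and $N=0$. So we may assume that each contains a vertex.

At every vertex $t$ we give a value to each of the three faces there. A tile $V$
receives the value $g(V)$. If $t\in\partial D$, then the outer face receives a
value $o(t)$. We take $o(t)=1$ on the top and $o(t)=0$ on the bottom; on the left
and right sides we take $o(t)=g(V)$, where $V$ is either of the two tiles at $t$.
Looking along $e_j(t)$ away from $t$, let $I_j(t)$ be the value on the left minus
the value on the right. Define
\[
 F=\sum_t\sum_{j=0}^2I_j(t)\,X_{e_j(t)} .
\]
We shall bound $\|F\|$ from above and from below.

Since $I_0(t)+I_1(t)+I_2(t)=0$, there is a complex number $c_t$ such that
$I_j(t)=\Re(c_t\omega^j)$ for each $j$, and $|c_t|^2=\frac23\sum_jI_j(t)^2$. The
functions $X_e$ are real, so $F=\Re\sum_tc_tY_t$. By Lemma~\ref{l_orth},
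\begin{equation}\label{upper}
 \|F\|^2\le\frac34\sum_t|c_t|^2=\frac12\sum_t\sum_jI_j(t)^2\le2\,\cE(g).
\end{equation}
For the last step, the term of $\cE(g)$ belonging to an inner edge occurs once at
each end of the edge, and once more at each end lying on the left or right side.
The term belonging to a segment of the top or bottom occurs at most twice.

Next we find the coefficient of each $X_e$ in $F$. For an inner edge, the
contributions of the two ends cancel. For a boundary edge running anticlockwise
from $t$ to $t'$ along a tile $V$, the coefficient is
\[
 \big(g(V)-o(t)\big)+\big(o(t')-g(V)\big)=o(t')-o(t).
\]
This vanishes if the edge lies in the top or in the bottom. Every other boundary
edge has an interior point on the left side or on the right side. The coefficients
telescope, adding up to $-1$ on the left and to $1$ on the right.

Let $W$ be one of the clusters counted by $N$, and let $L$ be its outer boundary.
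Then $L$ is a cycle of $\eta$ that meets the top and the bottom and avoids both
sides. Each side is connected, so it lies in a single component of
$\Gamma\setminus L$. These two components are distinct, because $L$ separates the
two sides in $D$. Hence $F(\eta,L,C)$ equals $-1$ for one component $C$ and $1$ for
another. Different clusters give different cycles, so $\|F\|^2\ge2\,\E_{1/2}N$. The
lemma now follows from \eqref{upper}.
\end{proof}

\subsection{From counting to crossing}

If white vertical crossings were very likely, then so would black ones be, and the
two colours would alternate many times. Following~\cite{GHZ}, we make this precise
by dividing up the top.

\begin{proof}[Proof of Theorem~\ref{th_RSW}]
For a set $J$ of segments of the top, let $W(J)$ be the event that some white
cluster contains a segment in $J$ and meets the bottom. Let $B(J)$ be the
corresponding event for black, and put
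\[
 \kappa(J)=-\log\big(1-\Pr_{1/2}(W(J))\big).
\]
By Harris' Lemma, $\kappa(J\cup J')\le\kappa(J)+\kappa(J')$. A single segment has
$\kappa\le\log2$, since its tile is black with probability $1/2$.

Going from left to right, group the segments into blocks $J_1,\ldots,J_k$, ending
each block as soon as its $\kappa$-value reaches $\log6$. Then
$\log6\le\kappa(J_i)<\log12$ for every $i$, and the segments left over have
$\kappa<\log6$. Therefore
\begin{equation}\label{blocks}
 -\log\Pr_{1/2}(H(D))=\kappa(\mathrm{top})\le k\log12+\log6 .
\end{equation}

By the symmetry between the colours, $W(J_i)$ and $B(J_i)$ both have probability at
least $5/6$. So for $1\le i\le k/3$ the event
\[
 B(J_{3i-2})\cap W(J_{3i-1})\cap B(J_{3i})
\]
has probability at least $1/2$. When it holds, some white cluster joins $J_{3i-1}$
to the bottom and is confined between two black paths from the top to the bottom.
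This cluster is counted by $N$, and different values of $i$ give different
clusters. By Lemma~\ref{l_count},
\[
 \cE(g)\ge\E_{1/2}N\ge\lfloor k/3\rfloor/2\ge(k-2)/6 .
\]
Substituting $k\le6\,\cE(g)+2$ into \eqref{blocks} gives the result, since
$6\log12<15$ and $2\log12+\log6<7$.
\end{proof}

\subsection{Voronoi rectangles}

We now return to the Voronoi tiling of a non-degenerate set $Z$.

\begin{corollary}\label{c_rect}
Let $R$ be an $\ell$ by $h$ rectangle with sides parallel to the axes, where
$\ell\ge h\ge8r$. If $Z$ is $(\Lambda,r)$-regular on the $2r$-neighbourhood of $R$,
then $R$ has a black crossing in the long direction with probability at least
$\exp(-7-240\Lambda\ell/h)$. The same holds for white.
\end{corollary}

\begin{proof}
Take $R=[x,x+\ell]\times[y,y+h]$. Let $\varphi$ be the continuous function that is
$0$ up to $y+2r$, is $1$ from $y+h-2r$ on, and is linear in between. Its slope is at
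most $2/h$. For $z=(z_1,z_2)\in Z$, give the tile $V(z)\cap R$ the value
$g=\varphi(z_2)$.

By \eqref{near}, tiles meeting the top have $g=1$ and tiles meeting the bottom have
$g=0$. Also, the centres of all the tiles lie in good squares of total area at most
$(\ell+6r)(h+6r)\le4\ell h$. Hence
\[
 \cE(g)\le(2/h)^2\cdot4\Lambda\ell h=16\Lambda\ell/h,
\]
and Theorem~\ref{th_RSW} applies.
\end{proof}

The annulus $Q(x,2s)\setminus Q(x,s)$ is the union of four $4s$ by $s$ rectangles.
Thus, by Harris' Lemma, if $s\ge8r$ and $Z$ is $(\Lambda,r)$-regular on
$Q(x,2s+2r)$, then
\begin{equation}\label{circuit}
 \Pr_{1/2}\big(\hbox{a black circuit in this annulus surrounds $x$}\big)\ge c_0,
\end{equation}
where $c_0>0$ depends only on $\Lambda$. Again the same holds for white.

\begin{corollary}\label{c_arm}
There are $C$ and $0<\beta\le1$, depending only on $\Lambda$, with the following
property. If $b\ge4r$ and $Z$ is $(\Lambda,r)$-regular on $Q(x,b+2r)$, then for
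every $p\ge1/2$ the probability that a white path joins $Q(x,2r)$ to
$\partial Q(x,b)$ is at most $C(r/b)^\beta$.
\end{corollary}

\begin{proof}
We may assume that $p=1/2$. Apply \eqref{circuit} with $s=8r\cdot4^j$, for all
$j\ge0$ such that $2s\le b$. By \eqref{near} no cell meets two of these annuli, so
the circuits occur independently. Any one of them blocks the white path.
\end{proof}

\section{Irregular scales are rare}\label{sec_scales}

For $i\ge0$, let $N_i=N_i(\Lambda)$ be the number of integers $k\ge0$ such that $Z$
is not $(\Lambda,2^{k-i})$-regular on $Q(10\cdot2^k)$. We call $Z$ \emph{tame} if
\[
 \sum_{i\ge0}5^{-i}N_i(\Lambda)<\infty\quad\hbox{for some $\Lambda$.}
\]

For a stationary process, the ergodic theorem shows that each $N_i$ is finite when
$\Lambda$ is large enough. It provides no rate of convergence, whereas we shall
need a series over all scales to converge. The next lemma supplies the missing
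information. The point is that each location has a single largest scale at which
it is bad.

\begin{lemma}\label{l_tame}
A point process satisfying the hypotheses of Theorem~\ref{th_stat} is almost surely
tame.
\end{lemma}

\begin{proof}
Fix a positive integer $\Lambda$. For $x\in\RR^2$ and $j\in\Z$, let
$S(x,j)=x+[-2^{j-1},2^{j-1})^2$, and let $J(x)$ be the supremum of the integers $j$
for which $S(x,j)$ is bad. By stationarity, the law of $J(x)$ does not depend on
$x$.

Let $N'_i$ be the number of pairs $(k,x)$ such that
\[
 k\ge0,\qquad x\in2^{k-i}\Z^2\cap Q(11\cdot2^k),\qquad k-i\le J(x)\le k+4 .
\]
For each $k$ there are at most $23^24^i$ choices for $x$, so
\[
 \E N'_i\le23^24^i\sum_{k\ge0}\Pr\big(k-i\le J(0)\le k+4\big)\le23^24^i(i+5).
\]
Hence, almost surely, $\sum_i5^{-i}N'_i<\infty$ for every positive integer
$\Lambda$.

By \eqref{moment}, the stationary random measure $\mu$ has finite intensity. By the
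ergodic theorem, for almost every $Z$ we can therefore choose an integer $\Lambda$
and an $s_0$ such that $\mu(Q(s))\le\Lambda s^2$ and $Z\cap Q(s)\ne\emptyset$ for all
$s\ge s_0$.

Suppose that $2^k\ge s_0$ and $x\in Q(11\cdot2^k)$. For $j\ge k+5$ we have
$Q(2^k)\subset S(x,j)\subset Q(2^j)$, so $S(x,j)$ is good. Thus $J(x)\le k+4$. If
such a $k$ is counted by $N_i$, then $S(x,k-i)$ is bad for some
$x\in2^{k-i}\Z^2\cap Q(11\cdot2^k)$, and the pair $(k,x)$ is counted by $N'_i$.
Consequently $N_i\le N'_i+k_0$ for all $i$, where $k_0$ is the number of $k\ge0$
with $2^k<s_0$.
\end{proof}

\section{Crossing a rectangle when $p>1/2$}\label{sec_above}

Let $W_n$ be the event that $Q(2n)$ contains a white path of $\ell_\infty$-diameter
at least $n$. We show that $W_n$ is very unlikely when $p>1/2$ and $Z$ is regular on
a scale much smaller than $n$. The algorithm below is the usual exploration from a
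random line; similar ones are used for the Poisson model in~\cite{AhB,DRT}.

\begin{theorem}\label{th_above}
For every $\Lambda$ there are $C,c,\gamma>0$ such that, if $n\ge16r$ and $Z$ is
$(\Lambda,r)$-regular on $Q(10n)$, then for every $p\ge1/2$,
\[
 \Pr_p(W_n)\le C\exp\big(-c\,(p-1/2)(n/r)^\gamma\big).
\]
\end{theorem}

\begin{proof}
All constants in the proof depend only on $\Lambda$. Cut $Q(2n)$ into eight
horizontal $4n$ by $n/2$ rectangles, and also into eight vertical ones. If $W_n$
holds, then a white path crosses one of these sixteen rectangles in the short
direction. Let $R$ be one of them, say a horizontal one, and let $A$ be the event
that $R$ has a white top--bottom crossing. By Corollary~\ref{c_rect},
$\Pr_{1/2}(A)\le1-c_1$ for some $c_1>0$.

Choose a horizontal line through $R$ uniformly at random. Read the colours of the
tiles of $R$ that meet the line. Then, for as long as possible, read the colour of
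an unread tile adjacent to a tile already found to be white. This reveals every
white cluster of $R$ that meets the line, and so decides whether $A$ holds.

Put $b=\sqrt{rn}$, so that $4r\le b\le n$, and consider a tile $V(z)\cap R$. By
\eqref{near} it lies in $Q(z,2r)$. The line passes within distance $b$ of $z$ with
probability at most $4b/n$. If it does not, then the tile is read only if a white
path joins $Q(z,2r)$ to $\partial Q(z,b)$. By Corollary~\ref{c_arm}, for every
$p\ge1/2$ the tile is read with probability at most
\[
 \delta=4b/n+C(r/b)^\beta\le C'(r/n)^{\beta/2} .
\]

By Lemma~\ref{l_OSSS}, the quantity $\log\big(\Pr_p(A)/(1-\Pr_p(A))\big)$ decreases
at rate at least $1/\delta$ for $1/2\le p<1$. Hence
$\Pr_p(A)\le c_1^{-1}\exp(-(p-1/2)/\delta)$. Summing over the sixteen rectangles
gives the result, with $\gamma=\beta/2$.
\end{proof}

\section{Proofs of the main results}\label{sec_proofs}

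Theorems~\ref{th_stat} and~\ref{th_delone} both follow from a statement about a
single set $Z$.

\begin{lemma}\label{l_main}
Every tame non-degenerate set $Z$ has properties {\rm(i)}, {\rm(ii)} and
{\rm(iii)} of Theorem~\ref{th_stat}. If also $|Z\cap Q(n)|=O(n^2)$, then
$p_T(Z)=p_H(Z)=1/2$.
\end{lemma}

\begin{proof}
Fix $\Lambda$ as in the definition of tameness, so that $N_i=O(5^i)$. Say that $k$ is
\emph{regular at depth $i$} if $Z$ is $(\Lambda,2^{k-i})$-regular on
$Q(10\cdot2^k)$.

Let $p>1/2$. All but $N_4$ values of $k$ are regular at depth $4$. As $Z$ is locally
finite, no $k$ is regular at all large depths. So for each of these $k$ there is an
$i(k)\ge4$ such that $k$ is regular at depth $i(k)$ but not at depth $i(k)+1$. At
most $N_{i+1}$ values of $k$ have $i(k)=i$. By Theorem~\ref{th_above},
\begin{equation}\label{sum}
 \sum_{k\ge0}\Pr_p(W_{2^k})
 \le N_4+\sum_{i\ge4}N_{i+1}\,C\exp\big(-c\,(p-1/2)2^{\gamma i}\big)<\infty .
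\end{equation}

We first prove (i). Suppose that all black components are bounded. Given $m$, take
the cells meeting $Q(m)$ together with all black components that meet these cells.
Their union is bounded and connected, and all other cells adjacent to it are white.
Its outer boundary is thus a white circuit surrounding $Q(m)$. If the largest
$\ell_\infty$-norm of a point of this circuit lies in $(2^k,2^{k+1}]$, then
$W_{2^k}$ holds. Since $m$ is arbitrary, infinitely many of the events $W_{2^k}$
hold. By \eqref{sum} and the Borel--Cantelli lemma, this has probability $0$.

Next, consider the annuli $A_k=Q(2^{k+1})\setminus Q(2^k)$ with $k$ even and so
large that $k$ is regular at depth $4$. By convexity and \eqref{near}, a cell
meeting $A_k$ is contained in the interior of $Q(2^{k+2})$. Hence the colourings of
these annuli are independent.

For $p<1/2$, let $\varepsilon_k$ be the probability that a black path crosses $A_k$
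from the inside to the outside. Exchanging the colours in \eqref{sum} shows that
$\varepsilon_k\to0$. The probability that $C_0$ leaves $Q(n)$ is at most the product
of the $\varepsilon_k$ over those of our annuli that lie in $Q(n)$. There are
$\frac12\log_2n-O(1)$ of these, which proves (ii).

At $p=1/2$, each of our annuli contains a white circuit around the origin with
probability at least $c_0$, by \eqref{circuit}. Almost surely one of them does, so
$\theta_Z(1/2)=0$. For each fixed $i$, all large $k$ are regular at depth $i$. Given
$\rho$, we may therefore apply Corollary~\ref{c_rect} to $[0,\rho s]\times[0,s]$, or
to a square inside it, for all large $s$. This bounds from below the probabilities
of a black horizontal crossing and of a white vertical crossing, and proves (iii).

Finally, if $p>1/2$, then by (i) some fixed cell lies in an unbounded black
component with positive probability. Joining this cell to the origin by finitely
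many black cells, and using Harris' Lemma, we get $\theta_Z(p)>0$ and hence
$\chi_Z(p)=\infty$. If $p<1/2$, then $\theta_Z(p)=0$. Moreover, the centres of the
cells of $C_0$ lie in $C_0$, so (ii) and the bound $|Z\cap Q(n)|=O(n^2)$ give
$\chi_Z(p)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_stat}]
Almost surely $Z$ is tame, by Lemma~\ref{l_tame}, and $|Z\cap Q(n)|=O(n^2)$, by the
ergodic theorem. Now apply Lemma~\ref{l_main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_delone}]
Let $Z$ have parameters $a,b$. Delaunay edges have length at most $2b$, so the
degrees are bounded. Hence there is a $\Lambda=\Lambda(a,b)$ such that every square
of side at least $r=3b$ is good. It follows that $N_i\le i+O(1)$, so $Z$ is tame.
Lemma~\ref{l_main} then gives everything except the exponential bound.

Let $p<1/2$ and $m\ge16r$. Call $v\in\Z^2$ open if $Q(mv,2m)$ contains a black path
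of $\ell_\infty$-diameter at least $m$. By \eqref{near}, sets of sites at graph
distance at least $9$ have independent states. Apply Theorem~\ref{th_above} to
translates of $Z$, with the colours exchanged. It shows that we may choose
$m=m(p,a,b)$ so that each site is open with probability at most the constant $p_1$
given by Lemma~\ref{l_kdep} for $k=9$.

Let $U$ be the set of sites $v$ for which $Q(mv,m/2)$ meets $C_0$. If $C_0$ has
$\ell_\infty$-diameter greater than $4m$, then $U$ is a connected set of open sites
containing the origin. So $|U|$ has an exponential tail by Lemma~\ref{l_kdep}. In
each of the three senses, $|C_0|$ is at most a constant multiple of $|U|$. Thus
$\Pr_p(|C_0|\ge n)\le Ce^{-cn}$. Since $\Pr_p(C_0\ne\emptyset)\le7/8$, we can remove
the factor $C$ by decreasing $c$.
\end{proof}

For Theorem~\ref{th_benj} we need a version of Corollary~\ref{c_rect} that allows
tiles of very different sizes.

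\begin{corollary}\label{c_fat}
Consider a locally finite tiling of an open set by convex polygons, three meeting
at each vertex. Suppose that each polygon $V$ has at most $\Delta$ neighbours and
satisfies $(\diam V)^2\le\Delta\area V$. Let $D$ be a compact convex subset of the
open set, lying in a horizontal $4h$ by $h$ rectangle, whose top and bottom are
segments of the top and bottom of this rectangle. Then
$\Pr_{1/2}(H(D))\ge c(\Delta)>0$.
\end{corollary}

\begin{proof}
For each polygon $V$ meeting $D$, choose a point $y_V\in V\cap D$. Let $g(V)\in[0,1]$
be its height above the bottom divided by $h$, and put
$a_V=\min\{1,(\diam V)/h\}$. An inner edge between $V$ and $V'$ contributes at most
$(a_V+a_{V'})^2$ to $\cE(g)$, and a segment of the top or bottom belonging to $V$
contributes at most $a_V^2$. So $\cE(g)\le(2\Delta+2)\sum_Va_V^2$.

Shrink $V$ about $y_V$ by the factor $\min\{1,h/\diam V\}$. The result is a subset of
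$V$, within distance $h$ of $D$, of area at least $h^2a_V^2/\Delta$. These sets have
disjoint interiors and lie in a $6h$ by $3h$ rectangle, so $\sum_Va_V^2\le18\Delta$.
Now apply Theorem~\ref{th_RSW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_benj}]
Take the circle packing of $G$ described in Section~\ref{sec_ingred}. For each face
of $G$, the common tangents at the three points of contact meet at the incentre of
the triangle formed by the three centres. The segments from the incentres to the
points of contact divide the carrier into convex polygons, one circumscribed about
each circle. Three polygons meet at each vertex, and their adjacency graph is $G$.
By the ring lemma, the diameter of each polygon is at most a constant times the
radius of its circle. Hence Corollary~\ref{c_fat} applies for some $\Delta$.

If $G$ is recurrent, then the polygons tile the plane. By Corollary~\ref{c_fat} and
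Harris' Lemma, each annulus $Q(2s)\setminus Q(s)$ contains a white circuit around
the origin with probability at least $c(\Delta)^4$. Choose $s_1<s_2<\cdots$ growing
so fast that no polygon meets two of the corresponding annuli. Almost surely
infinitely many of these annuli contain white circuits, and then every black
cluster is finite.

If $G$ is transient, then the polygons tile the open unit disc. For $1/2<t<1$, apply
Corollary~\ref{c_fat} with $h=1/2$ to
\[
 D_t=\{(x,y):x^2+y^2\le t^2,\ |y|\le1/4\},
\]
whose left and right sides are circular arcs. With probability at least
$c(\Delta)$, a black path joins the segment $\{0\}\times[-1/4,1/4]$ to the circle of
radius $t$. Only finitely many polygons meet this segment, and each polygon is a
compact subset of the open disc. Letting $t\to1$, we see that there is an infinite
black cluster with probability at least $c(\Delta)$. By Kolmogorov's $0$--$1$ law,
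this probability is $1$.
\end{proof}

\section{Appendix}

Here we justify the sufficient condition for \eqref{moment} given in the
introduction. Let $R(z)$ be the largest distance from $z$ to a point of $V(z)$, so
that $R(z)\le\diam V(z)$.

\begin{lemma}\label{l_moment}
Let $Z$ be a stationary point process that is almost surely non-degenerate. Then
the expectation in \eqref{moment} is at most
$24\,\E\sum_{z\in Z\cap[0,1)^2}R(z)^2$. This is finite if
$\E|Z\cap[0,1)^2|^2<\infty$ and the probability that a given disc of radius $s$
contains no point of $Z$ is $O(s^{-5})$.
\end{lemma}

\begin{proof}
If $z\sim z'$, then some point of $V(z)\cap V(z')$ is equidistant from $z$ and $z'$,
so $|z-z'|\le2\min\{R(z),R(z')\}$. Let $F\subset Z$ be finite. By planarity, for each
$t$ the set $F_t=\{z\in F:R(z)^2>t\}$ spans at most $3|F_t|$ Delaunay edges.
Integrating over $t$ gives
\[
 \sum_{z\in F}\ \sum_{z'\in F,\ z'\sim z}|z-z'|^2\le24\sum_{z\in F}R(z)^2 .
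\]
Take $F=Z\cap Q(m)$, and on the left keep only the terms with $z\in Q(m-\ell)$ and
$|z-z'|\le\ell$. Take expectations, divide by $4m^2$, and let first $m$ and then
$\ell$ tend to infinity. This proves the first assertion.

Suppose that $s\ge2$ and that $R(z)\ge s$ for some $z\in Z\cap[0,1)^2$. Then an open
disc of radius $s$ with $z$ on its boundary contains no point of $Z$. This disc
contains one of a bounded number of fixed discs of radius $s/2$, so the event in
question has probability $O(s^{-5})$. Thus the maximum of $R(z)$ over
$z\in Z\cap[0,1)^2$ has a finite fourth moment, and the second assertion follows
from the Cauchy--Schwarz inequality.
\end{proof}

For each of the processes listed after Theorem~\ref{th_stat}, the number of points
in a square has finite variance, and a disc of radius $s$ is empty with probability
$O(e^{-cs^2})$; for the Ginibre process and the Gaussian zeros, see~\cite{HKPV}.
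Their correlation measures are absolutely continuous, so almost surely no four
points lie on a circle. Theorem~\ref{th_stat} therefore applies to all of them.

\end{document}
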